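\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{nota}[theo]{Notation}
\numberwithin{equation}{section}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cD{\mathcal D}
\def\cE{\mathcal E}\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cM{\mathcal M}
\def\cN{\mathcal N}\def\cO{\mathcal O}\def\cQ{\mathcal Q}\def\cT{\mathcal T}
\def\cV{\mathcal V}\def\cW{\mathcal W}\def\cZ{\mathcal Z}
\def\tB{\widetilde{\mathcal B}}\def\fq{\mathfrak q}\def\R{\mathbb R}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title{Friction and thermalization in slow--fast Hamiltonian systems}
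\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Hamiltonian systems with finitely many degrees of freedom in which
slow variables, such as particles of mass $M$, are coupled to one light particle
moving along an Anosov geodesic flow. As $M\to\infty$, we prove that on times of
order $M$ the slow variables follow a Langevin equation and relax exponentially
fast to microcanonical equilibrium, as predicted by Wilkinson, Berry--Robbins and
Jarzynski. The slow dynamics need be neither integrable nor ergodic, and the noise
may be degenerate: a chain of oscillators is thermalized through one of its ends.
The proof rests on a perturbation expansion for functions of the slow variables
with values in anisotropic Banach spaces.
\end{abstract}

\maketitle
\centerline{AMS classification numbers: 37D30, 37C30, 70K65, 82C31}
\tableofcontents

\section*{Introduction}

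A heavy particle in contact with a heat bath feels a friction and a random force,
and in time it reaches thermal equilibrium. The classical mechanical derivations
of this behavior use a bath with infinitely many degrees of freedom
\cite{FKM,DGL,JP}. Physicists have long argued that a single light particle should
suffice if its motion is chaotic. After Ott's work on adiabatic invariants
\cite{Ott}, Wilkinson \cite{Wil} and Berry and Robbins \cite{BR} computed the
deterministic friction that such a particle exerts on a slow system. Jarzynski
\cite{Jar} predicted that friction and noise together bring the slow system to
equilibrium. For a mass $M$ this should take a time of order $M$. These arguments
are formal.

The rigorous theory starts with the averaging theorem of Anosov and Kasuga
\cite{An,Ka}. It covers times of order $\sqrt M$, during which the slow variables
follow an averaged flow that conserves an adiabatic invariant and therefore does
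not relax. Fluctuations around the averaged motion are studied in \cite{Ki,DSL2}.
The diffusive time scale has been reached in two main situations. When the
averaged flow is trivial, Dolgopyat \cite{Do} proved a diffusion limit, which
Dolgopyat and Liverani \cite{DL} applied to the exchange of energy between weakly
coupled geodesic flows. For one slow variable whose averaged dynamics has sinks,
De Simoi and Liverani \cite{DSL1} described the statistics at all times. The
averaged flow of a heavy particle is nontrivial and conservative, so it is of
neither type. For a heavy disk hit by one light particle, Chernov and Dolgopyat
\cite{CD} derived the random force on times too short for friction to act, and
left longer times open. Special orbits along which the adiabatic invariant drifts
were constructed in \cite{BG}. See \cite{LiICM} for a survey, and \cite{STGR} for
the question of equilibration.

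We prove the Langevin description and the approach to equilibrium when the light
particle follows an Anosov geodesic flow. To our knowledge, this is the first
proof of either statement for a slow--fast Hamiltonian system with a nontrivial
averaged flow. Put $\ep=M^{-1/2}$. The difficulty is that the averaged flow runs
for a time $\ep^{-1}$ before friction has any effect. This flow may have a mixed
phase space, so the problem cannot be reduced to a few smooth first integrals.
Moreover, the noise acts only on some of the momenta.

The functional setting draws on the work of Demers, P\`ene and Zhang \cite{DPZ} on randomly
deformed billiards. They let a family of hyperbolic systems act on one anisotropic
Banach space, take functions of the driving coordinate with values in that space,
and apply the Nagaev--Guivarc'h perturbation method to these functions. We use the
slow variable $z$ as the driving coordinate. Since $z$ is itself driven by the
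fast motion, the analogue of their Fourier parameter in our expansion is the operator
$\ep\nabla_z$, and that of the leading eigenvalue is a differential operator. Its
first two terms form the Langevin generator. The third term cannot simply be
dropped, because the averaged flow creates structure down to the scale
$\sqrt\ep$, and a direct bound then gives an error of order one. The invariance of
the Liouville measure puts this term in divergence form along the noisy
directions, and a hypocoercive estimate shows that it is negligible.

The other tools also have known sources. Our Banach spaces are a simple version of
those in \cite{BT,FS,DZ}, and their dependence on parameters is handled as in
\cite{KL,GL,GB}. We use perturbed test functions \cite{PSV}, standard pairs
\cite{Do,CD}, and the modified energies of hypocoercivity \cite{Vi}; see \cite{BL}
for spectral gaps of degenerate diffusions with small noise. Smoothness is
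essential here: we do not treat billiards, and we make no claim of ergodicity at a
fixed value of $M$.

Section~\ref{sec:nota} describes the model and gives examples, and
Section~\ref{sec:main} contains the results. Section~\ref{sec:ops} develops the
spectral theory of the fast flows and the perturbation expansion. The theorems are
proved in Section~\ref{sec:proofs}. Three technical lemmas are proved in the
appendices.

\section{Notation and assumptions}\label{sec:nota}

\subsection{The light particle}
All manifolds and data are $C^\infty$. Let $N$ be a closed connected manifold of
dimension $d\ge2$, let $\Lambda\subset\R^l$ be open and convex, and let
$(g_\lambda)_{\lambda\in\Lambda}$ be a family of metrics on $N$ with Anosov
geodesic flows, for instance metrics of negative curvature. We identify the unit
cotangent bundle of every $g_\lambda$ with $\Sigma=(T^*N\setminus0)/\R_+$. The
unit speed geodesic flows $\gamma^\lambda_t$ then act on one space, and preserve
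their Liouville probability measures $\mu_\lambda$. Let $\vol(\lambda)$ be the
volume of $(N,g_\lambda)$. With $\mathbf v$ the unit velocity at $x\in\Sigma$, set
\[
f_a(x,\lambda)=-\tfrac12(\partial_{\lambda_a}g_\lambda)(\mathbf v,\mathbf v)
 +\tfrac1d\,\partial_{\lambda_a}\log\vol(\lambda),\qquad
D_{ab}(\lambda)=\int_0^\infty\!\!\int_\Sigma f_a\,(f_b\circ\gamma^\lambda_t)\,d\mu_\lambda\,dt .
\]
Each $f_a$ has mean zero. The integral converges, because contact Anosov flows
have exponential decay of correlations for smooth observables \cite{Li}. The
matrix $D$ is symmetric, since the $f_a$ are even in $\mathbf v$. We show in
Section~\ref{sec:cohom} that it is smooth in $\lambda$.

\subsection{Coupling to a slow system}
Let $\cZ$ be a closed connected symplectic manifold with volume $dz$, and let
$\Xi_h$ be the Hamiltonian vector field of $h:\cZ\to\R$. Given $H_0:\cZ\to\R$ and
$\lambda:\cZ\to\Lambda$, consider
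\begin{equation}\label{eq:ham}
H(q,p,z)=H_0(z)+\tfrac12|p|^2_{g_{\lambda(z)}},\qquad
\dot q=\partial_pH,\quad \dot p=-\partial_qH,\quad \dot z=\ep\,\Xi_{H(q,p,\cdot)}(z).
\end{equation}
This is a Hamiltonian system in which the symplectic form of $\cZ$ is multiplied
by $\ep^{-1}$. Fix an energy $E$ and a connected component $Z$ of $\{H_0<E\}$. On
$Z$ define the speed of the light particle and the adiabatic invariant by
\[
J=\sqrt{2(E-H_0)},\qquad I=\vol(\lambda)^{1/d}J .
\]
The set $\cM=\{H=E,\ z\in Z\}$ is invariant, because $\{p=0\}$ is, and we identify
it with $\Sigma\times Z$. We write $\Phi_t$ for the flow on $\cM$ and $z_t$ for
the slow coordinate at time $t$. The microcanonical probability measure is
\[
m=\mu_z(dx)\,w(dz),\qquad \mu_z=\mu_{\lambda(z)},\qquad
w=\mathrm{const}\cdot\vol(\lambda)\,J^{d-2}\,dz .
\]
Let $\langle v\rangle(z)=\mu_z(v(\cdot,z))$. The generator of $\Phi_t$ is
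$G=X+\ep W$. Here $X=X_z$ generates the frozen flow
$\psi^z_t=\gamma^{\lambda(z)}_{J(z)t}$, and
\begin{equation}\label{eq:W}
W=B+J^2\sum_{a=1}^lf_aY_a,\qquad Y_a=\Xi_{\lambda_a},\qquad
B=\Xi_{H_0}-\tfrac2d(E-H_0)\,\Xi_{\log\vol(\lambda)} .
\end{equation}
Both $X$ and $W$ preserve $m$. The averaged field $B$ is smooth on $\cZ$, and on
$Z$ it equals $-J^2\Xi_{\log I}$. Its flow $\bar\Phi_\tau$ preserves
$\overline Z$, $I$ and $w$. We denote by $Y_a^*$ the adjoint of $Y_a$ in $L^2(w)$
and set
\begin{equation}\label{eq:D}
\Gamma=J^3D(\lambda),\qquad \cD u=-\sum_{a,b}Y_a^*(\Gamma_{ab}Y_bu).
\end{equation}

\subsection{Assumptions}
The following conditions are in force throughout.

\smallskip\noindent{\bf (H1) Regular energy.} We have $dH_0\ne0$ on $\partial Z$.
The case $Z=\cZ$ is allowed.

\smallskip\noindent{\bf (H2) Effective coupling.} The matrix $D(\lambda(z))$ is
positive definite for $z\in\overline Z$.

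\smallskip\noindent{\bf (H3) Controllability.} At every $z\in\overline Z$, the
vectors $(\bar\Phi_\tau^*Y_a)(z)$, $\tau\ge0$, $1\le a\le l$, span $T_z\cZ$.

\smallskip
By \cite{Ra,Liv}, a smooth function of mean zero has zero asymptotic variance if
and only if its integral over every closed geodesic vanishes. So (H2) says that no
nontrivial combination of the $f_a$ has this property. Differentiating at
$\tau=0$, we see that (H3) holds if the fields $Y_a$, $[B,Y_a]$,
$[B,[B,Y_a]],\dots$ span at every point.

\subsection{Applications}\label{sec:appl}
Let $g$ have negative curvature and let
$g_\lambda=\exp(2\sum\lambda_a\sigma_a)g$, where $1,\sigma_1,\dots,\sigma_l$ are
linearly independent functions on $N$ and $\Lambda$ is a small ball. Then $-f_a$
is $\sigma_a$ minus its mean. A function on $N$ whose integral over every closed
geodesic of an Anosov metric vanishes is zero \cite{DS}. Hence (H2) holds.

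\smallskip\noindent\emph{Heavy particles.} Consider, for $(Q,P)\in\R^{2n}$,
\begin{equation}\label{eq:heavy}
H=\frac{|P|^2}{2M}+U(Q)+\frac12|p|^2_{g_{\lambda(Q)}},
\end{equation}
where $U\to+\infty$ at infinity and $E>\min U$ is a regular value of $U$. In the
variables $z=(Q,V)$, $V=P/\sqrt M$, this is \eqref{eq:ham} with $\ep=M^{-1/2}$ and
$H_0=\frac12|V|^2+U$. The set $\overline Z$ is compact, and $\lambda$ need only be
defined near it. Making $H_0$ and $\lambda$ constant far from $\overline Z$, we may
take for $\cZ$ a large torus. Condition (H1) holds. If $Q\mapsto\lambda(Q)$ is an
immersion, the $Y_a$ span the directions $\partial_{V_i}$, and
$[B,\partial_{V_i}]=-\partial_{Q_i}$ modulo these directions. So (H3) holds for
every $U$.

\smallskip\noindent\emph{A chain coupled at one end.} In \eqref{eq:heavy} take
$l=1$, let $\lambda$ be a function of $Q_1$ with nonvanishing derivative, and let
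\[
U=\sum_iU_i(Q_i)+\sum_{i<n}U_{i,i+1}(Q_{i+1}-Q_i),\qquad U_{i,i+1}''>0 .
\]
Then $Y_1$ is a nonzero multiple of $\partial_{V_1}$. Modulo $\partial_{V_1}$ we
have $[B,\partial_{V_i}]=-\partial_{Q_i}$ and
$[B,\partial_{Q_i}]=\sum_j(\partial_i\partial_jU)\partial_{V_j}$. By induction on
$i$ the brackets span, so (H3) holds. This is the propagation of noise along a
chain familiar from \cite{EPR}. Pinned harmonic, Toda and convex
Fermi--Pasta--Ulam--Tsingou chains are included.

\smallskip\noindent\emph{Spins.} If $\cZ=(S^2)^n$, $E>\max H_0$ and $\lambda$ is
an immersion, then $Z=\cZ$ and the $Y_a$ span. So (H1) and (H3) hold for every
$H_0$.

\section{Main results}\label{sec:main}

\subsection{Friction and noise}
Let $(\zeta_\tau)_{\tau\ge0}$ be the diffusion on $Z$ with generator $B+\ep\cD$.
We shall see that it does not reach $\partial Z$ from $w$-almost any point, and
that it preserves $w$. Its time $\tau$ corresponds to the physical time
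$t=\tau/\ep$.

\begin{theo}[Langevin approximation]\label{th:langevin}
Let $\rho$ be a probability density with respect to $m$, and let $\zeta_0$ have
law $\langle\rho\rangle w$. For bounded measurable functions
$\phi_1,\dots,\phi_n$ on $Z$ and $s_0>0$,
\[
\int_\cM\rho\prod_{i=1}^n\phi_i(z_{t_i})\,dm
 =\mathbb E\Big[\prod_{i=1}^n\phi_i(\zeta_{\ep t_i})\Big]+o(1)\qquad\text{as }\ep\to0,
\]
uniformly for $0\le t_1\le\dots\le t_n\le s_0\ep^{-2}$. If $Z=\cZ$ and
$\rho,\phi_1,\dots,\phi_n$ are smooth, the error is $O(\sqrt\ep)$, with no
restriction on the times.
\end{theo}

\subsection{Thermalization}
\begin{theo}[Convergence to equilibrium]\label{th:therm}
There is $c>0$ such that, for all $\rho\in L^2(m)$, $\phi\in L^2(w)$ and $s_0>0$,
\[
\Big|\int_\cM\rho\,\phi(z_t)\,dm-m(\rho)\,w(\phi)\Big|
 \le e^{-c\ep^2t}\|\rho\|_{L^2}\|\phi\|_{L^2}+o(1)\qquad\text{as }\ep\to0,
\]
uniformly for $0\le t\le s_0\ep^{-2}$. If $Z=\cZ$ and $\rho,\phi$ are smooth, the
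error is $O(\sqrt\ep)$, uniformly for all $t\ge0$.

On the other hand, if $\ep\to0$ and $\ep^2t\to0$, then $I(z_t)-I(z_0)\to0$ in
$m$-probability.
\end{theo}

The last assertion shows that the time scale $\ep^{-2}$ is optimal unless $I$ is
constant, which never happens when $Z\ne\cZ$. Near $\partial Z$ the light particle
is no longer fast and hyperbolicity may be lost. This is why, for $Z\ne\cZ$, we
restrict the time and obtain no rate in $\ep$.

\subsection{Time averages}
The next result has no upper restriction on time, and it applies to observables
of the whole system. It is an asymptotic form of the ergodic hypothesis.

\begin{theo}[Time averages and microcanonical averages]\label{th:avg}
For $F\in L^2(m)$ and $s>0$,
\[
\limsup_{\ep\to0}\ \sup_{t\ge s\ep^{-2}}
 \Big\|\frac1t\int_0^tF\circ\Phi_{t'}\,dt'-m(F)\Big\|^2_{L^2(m)}\le\frac2{cs}\|F\|_{L^2(m)}^2 .
\]
In particular, the infinite time average of $F$ tends to $m(F)$ in $L^2(m)$ as
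$\ep\to0$.
\end{theo}

\subsection{Heavy particles}
For the system \eqref{eq:heavy}, let $\widetilde D=(d\lambda)^TD\,d\lambda$. Since
$\partial_{V_i}J=-V_i/J$, formula \eqref{eq:D} reads
$\cD=J^3\widetilde D:\nabla_V^2-(d+1)J\,\widetilde DV\cdot\nabla_V$. So $\zeta$
solves $dQ=V\,d\tau$ and
\begin{equation}\label{eq:sde}
dV=\Big(-\nabla U+\frac{J^2}d\nabla\log\vol(\lambda)\Big)d\tau
 -\ep(d+1)J\,\widetilde DV\,d\tau+(2\ep J^3\widetilde D)^{1/2}\,d\mathbf B_\tau ,
\end{equation}
where $\mathbf B$ is a Brownian motion and $J^2=2(E-U)-|V|^2$. The three terms are
the adiabatic force, the friction of \cite{Wil,BR} and the noise of \cite{Jar}.

\begin{cor}[Equipartition]
Suppose that \eqref{eq:heavy} satisfies {\rm(H2)} and {\rm(H3)}, as the first two
examples of Section~\ref{sec:appl} do. For any fixed absolutely continuous initial
law on $\cM$, as $M\to\infty$ and then $s\to\infty$, the law of $(Q,V)$ at time
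$sM$ tends weakly to
\[
\mathrm{const}\cdot\vol(\lambda(Q))\,\big(E-U(Q)-\tfrac12|V|^2\big)^{d/2-1}dQ\,dV\quad\text{on }Z .
\]
In this limit all $n+d$ degrees of freedom have the same mean kinetic energy.
\end{cor}

This follows from Theorem~\ref{th:therm}, after approximating the initial density
in $L^1$ by bounded ones. The last assertion is the identity
$w(V_i^2)=w(J^2)/d$, obtained by integration by parts in $V_i$.

\section{Transfer operators}\label{sec:ops}

Let $\cL^z_tv=v\circ\psi^z_t$. This is the transfer operator of $\psi^z_{-t}$ with
respect to $\mu_z$. Let $E^0_z\oplus E^s_z\oplus E^u_z$ be the Anosov splitting,
and let $E^*_z$ be the annihilator of $E^0_z\oplus E^s_z$. These bundles depend
continuously on $z$. We write $\tilde\psi^z_t$ for the lift of $\psi_t^z$ to
$T^*\Sigma$.

We use pseudodifferential operators on $\Sigma$, with microsupport denoted by
$\WF$. Besides composition and elliptic regularity, we need two facts
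\cite[\S18.1]{Ho}. First, $A\cL^z_t=\cL^z_tA_t$, where the microsupport and the
principal symbol of $A_t$ are those of $A$ transported by $\tilde\psi^z_t$.
Second, if $A$ has order $j$ and principal symbol bounded by $c|\xi|^j$, then for
every $c'>c$,
\begin{equation}\label{eq:sharp}
\|Av\|_{L^2}\le c'\|v\|_{H^j}+C\|v\|_{H^{j-1}} .
\end{equation}
Here $\|v\|_{H^j}=\|L^jv\|_{L^2}$, $L=(1+\Delta)^{1/2}$, and $\Delta\ge0$ is the
Laplacian of a fixed metric on $\Sigma$.

\subsection{Banach spaces $\cB^{j,k}$ and the class $\tB$}
Fix $z_0\in Z$. Write each covector as $\xi=\xi^-+\xi'$, where
$\xi^-\in E^*_{z_0}$ and $\xi'$ annihilates $E^u_{z_0}$. Choose $A$ of order $0$,
with principal symbol in $[0,1]$, such that $\WF(A)$ misses $E^*_{z_0}$ and $A$ is
microlocally the identity on an open cone $\cO$ containing $\{|\xi^-|\le|\xi'|\}$.

Under $\tilde\psi_t^{z_0}$, $t\ge0$, the component $\xi^-$ contracts
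exponentially. The norm of $\xi'$ stays above a fixed multiple of its initial
value, and it grows exponentially if $|\xi'(X_{z_0})|/|\xi'|$ is small. On
$\WF(A)$ we have $|\xi'|\ge c|\xi|$. Hence there are $c_0,T>0$ such that, for
$t\in[T,T+1]$ and $z=z_0$,
\begin{itemize}
\item[(a)] $\tilde\psi^z_t(\WF(A))\subset\cO$;
\item[(b)] $|\tilde\psi^z_t\xi|>4|\xi|$ if $\xi\in\WF(A)$ and
 $|\xi(X_{z_0})|\le c_0|\xi|$;
\item[(c)] $|\tilde\psi^z_t\xi|<|\xi|/4$ if $\tilde\psi^z_t\xi\notin\cO$.
\end{itemize}
These properties persist for $z$ in a small closed ball $O$ around $z_0$. We
define the Sobolev norms using $L^2(\mu_{z_0})$. Shrinking $O$, we may assume for
$z\in O$ that $\WF(A)$ misses $E^*_z$, that $\cO$ contains the nonzero covectors
annihilating $E^u_z$, that $X_z$ is elliptic on
$\{|\xi(X_{z_0})|\ge c_0|\xi|/2\}$, and that $\|\cL^z_t\|_{L^2}\le3/2$ for all
$t$.

For integers $j\ge0$, $k\ge1$, let $\cB^{j,k}\subset H^{-k}$ be the completion of
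$C^\infty(\Sigma)$ for the norm
\[
\|v\|_{j,k}=\|Av\|_{H^j}+\|v\|_{H^{-k}} .
\]
The embedding $\cB^{j,k}\subset\cB^{j-1,k+1}$ is compact by Rellich's theorem. The
same spaces serve for all $z\in O$.

Next we introduce the functions of the slow variable. Let $\tB$ be the set of
smooth maps $v$ from $Z$ to the distributions on $\Sigma$ with the following
property: $A'v\in C^\infty(\Sigma\times O')$ whenever $O'\subset Z$ is open and
$\WF(A')$ misses $E^*_z$ for all $z\in O'$. This class contains $C^\infty(\cM)$.
It is stable under differential operators in $(x,z)$ with smooth coefficients.
Since $E^*_z$ is invariant, it is also stable under $\cL^z_t$ and under averages
of $\cL_t^z$ over bounded time intervals. If $v\in\tB$, then for every $i$ we have
$v\in C^i(O;\cB^{j,k})$ for all $j$ and all large $k$; membership in the
completion follows by mollification.

\subsection{Lasota--Yorke inequality and quasicompactness}
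Let $\theta$ be a smooth probability density supported in $(T,T+1)$, and let
$\cK_z=\int\theta(t)\cL^z_t\,dt$.

\begin{lem}\label{lem:LY}
Uniformly for $z\in O$,
\begin{align*}
\|\cK_zv\|_{j,k}&\le\tfrac12\|v\|_{j,k}+C\|v\|_{j-1,k+1}&&(j\ge1),\\
\|(\partial_z^\alpha\cK_z)v\|_{j-|\alpha|,k+|\alpha|}&\le C\|v\|_{j,k}&&(j\ge|\alpha|\ge0).
\end{align*}
\end{lem}

\begin{proof}
Write $L^jA=A_1+A_2$, where $\WF(A_1)$ lies in the set considered in (b), the
principal symbol of $A_1$ is bounded by $|\xi|^j$, and $X_z$ is elliptic on
$\WF(A_2)$. For every $n$ the operator
$X_z^n\cK_z=(-1)^n\int\theta^{(n)}\cL^z_t\,dt$ is bounded on each Sobolev space,
so $A_2\cK_z$ is smoothing. Next, $A_1\cL^z_t=\cL^z_tA_{1,t}$. By (a),
$A_{1,t}=A_{1,t}A$ modulo a smoothing operator. By (b), the principal symbol of
$A_{1,t}$ is at most $4^{-j}|\xi|^j$. Thus \eqref{eq:sharp} gives
\[
\|A\cK_zv\|_{H^j}\le\tfrac12\|Av\|_{H^j}+C\|v\|_{j-1,k+1}.
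\]
Similarly, $L^{-k}\cL^z_t=\cL^z_tA_{3,t}$ with $A_{3,t}$ of order $-k$. By (c),
the principal symbol of $A_{3,t}(1-A)$ is at most $4^{-k}|\xi|^{-k}$, while
$\|A_{3,t}Av\|_{L^2}\le C\|Av\|_{H^{j-1}}$. Hence
\[
\|\cK_zv\|_{H^{-k}}\le\tfrac12\|v\|_{H^{-k}}+C\|v\|_{j-1,k+1},
\]
and the first inequality follows.

For the second, $\partial_z^\alpha\cL^z_t=\cL^z_tP_\alpha$ with $P_\alpha$ a
differential operator of order $|\alpha|$. By (a), $A\cL^z_tP_\alpha$ is $\cL^z_t$
composed with an operator of order $|\alpha|$ microsupported in $\cO$.
\end{proof}

\begin{lem}\label{lem:gap}
For $j\ge1$, the spectral radius of $\cK_z$ on
$\{v\in\cB^{j,k}:\mu_z(v)=0\}$ is less than $1$. For $j\ge2$, the operators
$\cQ_z=1-\cK_z+\mu_z(\cdot)\mathbf1$, $z\in O$, have uniformly bounded inverses on
$\cB^{j,k}$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:LY},
$\|\cK_z^nv\|_{j,k}\le2^{-n}\|v\|_{j,k}+C_n\|v\|_{j-1,k+1}$. Such an inequality,
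together with the compact embedding, bounds the essential spectral radius by $1/2$
\cite{He}. So the spectral projector $\mathcal P$ for the spectrum of modulus at
least $1$ has finite rank. Let $v$ be smooth with $\mu_z(v)=0$. Since the flow is
mixing, $\cK_z^nv\to0$ as a distribution. Hence $\cK^n_z\mathcal Pv\to0$ in a
finite dimensional space on which all eigenvalues have modulus at least $1$, and
so $\mathcal Pv=0$. The first claim follows by density. It implies that each
$\cQ_z$ is invertible.

Suppose that $\|v_n\|_{j,k}=1$ and $\|\cQ_{z_n}v_n\|_{j,k}\to0$. By
Lemma~\ref{lem:LY}, $\|v_n\|_{j-1,k+1}$ is bounded below. Along a subsequence,
$z_n\to z$ and $v_n\to v\ne0$ in $\cB^{j-1,k+1}$. Then $\cQ_zv=0$, which is
impossible.
\end{proof}

\subsection{The cohomological equation}\label{sec:cohom}
\begin{prop}\label{prop:R}
For $v\in\tB$ with $\langle v\rangle=0$ there is $Rv\in\tB$ such that $XRv=-v$ and
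$\langle Rv\rangle=0$. If $f$ and $v$ are smooth, then
$\langle f\,Rv\rangle=\int_0^\infty\langle f\,\cL^z_tv\rangle\,dt$.
\end{prop}

\begin{proof}
The equation contains no derivative in $z$, so local solutions can be glued by a
partition of unity. On $O$ let $v_1=\cQ_z^{-1}v=\sum_{n\ge0}\cK_z^nv$. We have
\[
v_1(z')-v_1(z)=\cQ_{z'}^{-1}\big[v(z')-v(z)-(\cQ_{z'}-\cQ_z)v_1(z)\big].
\]
By Lemmas~\ref{lem:LY} and \ref{lem:gap}, $v_1$ is differentiable after a fixed
loss in the indices $(j,k)$, and
$\partial v_1=\cQ_z^{-1}(\partial v-(\partial\cQ_z)v_1)$. The index $j$ is
arbitrary. By induction, for every $i$ we get $v_1\in C^i(O;\cB^{j,k})$ for all
$j$ and all large $k$. In particular $Av_1$ is smooth.

Now suppose that $\WF(A')$ misses $E^*_{z_1}$. As $t\to\infty$, the directions in
$\tilde\psi^{z_1}_t(\WF(A'))$ approach the annihilator of $E^u_{z_1}$. So for $n$
large these sets lie in $\cO$ for all $t\in[nT,nT+n]$, and the same holds for $z$
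near $z_1$. The identity $v_1=\cK_z^nv_1+\sum_{i<n}\cK_z^iv$ shows that $A'v_1$ is
smooth near $z_1$. Thus $v_1$ is of class $\tB$ on the interior of $O$.

Let $\Theta(t)=\int_t^\infty\theta$ for $t\ge0$, and
$\cV_z=\int_0^\infty\Theta(t)\cL^z_t\,dt$. Then $X\cV_z=\cK_z-1$, so $Rv=\cV_zv_1$
has the required properties. The last formula follows by dominated convergence,
since the correlations are integrable and $\sum_{n\ge0}\Theta*\theta^{*n}=1$ on
$[0,\infty)$.
\end{proof}

Nothing above depends on the nature of the parameter. Taking $\lambda$ in place of
$z$, we see that $D$ is smooth on $\Lambda$.

\subsection{The perturbation expansion}
In the next statement $\Pi$ plays the role of the leading eigenprojection in the
Nagaev--Guivarc'h method, and $\ep\cA$ that of the leading eigenvalue.

\begin{theo}\label{th:expansion}
There are differential operators $\Pi_n$ $(1\le n\le3)$ and $\cE_n$
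$(4\le n\le6)$ in $z$, of order at most $n$ and with coefficients in $\tB$, and
operators $\cC_a$ of order at most $2$ with coefficients in $C^\infty(Z)$, such
that the following holds. All these operators annihilate constants, and
\[
G\,\Pi=\ep\,\Pi\cA+\sum_{n=4}^6\ep^n\cE_n,
\]
where $\Pi=1+\sum_{n=1}^3\ep^n\Pi_n$, $\cA=B+\ep\cD+\ep^2\cD_3$ and
$\cD_3=\sum_aY_a^*\cC_a$.
\end{theo}

\begin{proof}
Put $\Pi_0=1$ and define, for $n=1,2,3$,
\[
\cD_n=\langle W\Pi_{n-1}\,\cdot\,\rangle,\qquad
\Pi_n=R\Big(W\Pi_{n-1}-\sum_{i=1}^n\Pi_{n-i}\cD_i\Big).
\]
By induction, the operator in parentheses has order at most $n$, annihilates
constants and has mean zero. So it is a finite sum $\sum v_iP_i$, with $v_i\in\tB$
of mean zero and scalar operators $P_i$ annihilating constants, and $R$ is applied
to each $v_i$. Then $X\Pi_n+W\Pi_{n-1}=\sum_{i\le n}\Pi_{n-i}\cD_i$. This is the
stated identity up to order $\ep^3$, and the remaining terms define the $\cE_n$.

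Clearly $\cD_1=B$. Let $\langle v\rangle=0$ and $h\in C_c^\infty(Z)$. Since $W$
preserves $m$, \eqref{eq:W} gives
\[
\int h\,Wv\,dm=-\int v\,Wh\,dm=-\sum_a\int\langle J^2f_av\rangle\,Y_ah\,dw .
\]
Thus $\langle Wv\rangle=-\sum_aY_a^*\langle J^2f_av\rangle$. With $v=\Pi_2u$ we
obtain the form of $\cD_3$. With $v=\Pi_1u=\sum_bJ^2(Rf_b)Y_bu$ we obtain
$\cD_2=\cD$, because $\langle f_aRf_b\rangle=J^{-1}D_{ab}$ by
Proposition~\ref{prop:R}.
\end{proof}

\subsection{Regularity of the law of the trajectory}
The coefficients in Theorem~\ref{th:expansion} are distributions, and we must
integrate them against the law of the trajectory, uniformly in time. For this we
stay away from $\partial Z$.

The sets $Z_\delta=\{z\in Z:I\ge\delta\}$ are compact and invariant under
$\bar\Phi$. Fix a smooth $\chi_1:\R\to[0,1]$, equal to $0$ on $(-\infty,1]$ and to
$1$ on $[2,\infty)$. Set $\chi=\chi_1(I/\delta)$ and $\kappa=\chi_1(4I/\delta)$ on
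$Z$, and extend both by zero. Then $B\chi=B\kappa=0$, $\chi$ is supported in
$Z_\delta$, and $\kappa=1$ on $Z_{\delta/2}$. If $Z=\cZ$, we fix $\delta$ so small
that $\chi=\kappa=1$.

\begin{nota}
Constants $C$ and $C_\delta$ are independent of $\ep$ and of the times. They may
depend on the observables, and on $s_0$ when $Z\ne\cZ$. Only $C_\delta$ may depend
on $\delta$. For fixed $\delta$, we always assume that $\ep$ is small enough.
\end{nota}

Let $\rho$ be smooth and bounded, and let
$\phi_1,\dots,\phi_n\in C^\infty(\cZ)$, where $n\ge0$. For
$t\ge t_n\ge\dots\ge t_1\ge0$ define the signed measure $\nu_t$ by
\begin{equation}\label{eq:nu}
\nu_t(F)=\int F\circ\Phi_t\cdot\rho\prod_{i=1}^n\phi_i(z_{t_i})
 \prod_{0\le jT_1\le t}\kappa(z_{jT_1})\,dm .
\end{equation}
The step $T_1=T_1(\delta)$ is chosen in Appendix~\ref{app:A}. Since $m$ is
invariant, $|\nu_t|\le Cm$.

In the next lemma, $\Sigma\times\cZ$ carries the product of a fixed metric on
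$\Sigma$ and $\ep^{-2}$ times a fixed metric on $\cZ$.

\begin{lem}\label{lem:reg}
For every $r$, the measure $\nu_t$ is an integral, over a parameter $\alpha$, of
measures $\varphi_\alpha\,d\!\vol_{\cW_\alpha}$. Here $\cW_\alpha$ is an immersed
manifold of dimension $d-1$, $\varphi_\alpha\in C^\infty_c(\cW_\alpha)$, and:
\begin{itemize}
\item[(i)] the length of each tangent vector to $\cW_\alpha$ is at most $C_\delta$
 times that of its $E^u_z$ component;
\item[(ii)] the second fundamental form of $\cW_\alpha$ and its first $r$
 covariant derivatives are bounded by $C_\delta$;
\item[(iii)] $\int\big(\sum_{i\le r}|\nabla^i\varphi_\alpha|\,d\!\vol_{\cW_\alpha}\big)d\alpha\le C_\delta\,m$
 as measures on $\cM$.
\end{itemize}
\end{lem}

Let $\vartheta\in C_c^\infty(\R)$ equal $1$ near $0$, and let
$S=\vartheta(\ep^{2\beta}\Delta)$. This is a smoothing operator in the variable
$x$, and $S\mathbf1=\mathbf1$.

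\begin{lem}\label{lem:pair}
Given $\delta$ and finitely many $v\in\tB$, there are $\beta>0$ and $r$ with the
following property. If $P$ is $X$ or multiplication by some $f_a$, and if
$h\in C^\infty(Z)$ is supported in $Z_\delta$, then
\[
|\nu_t(h\,Sv)|+\ep^{-3}\big|\nu_t(h\,[P,S]v)\big|
 \le C_\delta\sum_{i\le r}\ep^i\|\nabla^ih\|_{L^1(w)} .
\]
\end{lem}

Both lemmas are proved in Appendix~\ref{app:A}.

\section{Proofs of the limit theorems}\label{sec:proofs}

\subsection{The effective equation}
We first estimate the cost of the cutoff. Where $d\chi\ne0$, $J$ is comparable to
$\delta$, and each derivative of $\chi$, $J$ or the density of $w$ costs a factor
$\delta^{-2}$. So $|\cD\chi|+J^3|d\chi|^2\le C/\delta$. By (H1),
$w(Z\setminus Z_{2\delta})\le C\delta^d$. Since $d\ge2$,
\begin{equation}\label{eq:cap}
\int\big(1-\chi+|\cD\chi|+J^3|d\chi|^2\big)\,dw\le C\delta .
\end{equation}

If $Z\ne\cZ$, we modify $B+\ep\cD$ away from $Z_\delta$ to obtain an operator on
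the closed manifold $\cZ$. Choose a smooth positive measure $\hat w$ on $\cZ$,
equal to $w$ on $Z_{\delta/8}$. Put $\hat B=\kappa B$, which preserves $\hat w$,
and $\hat Y_a=\kappa Y_a$ for $a\le l$. Add finitely many fields $\hat Y_a$,
$a>l$, which vanish near $Z_\delta$ and span at each point outside $Z_{\delta/2}$.
Let $\hat\Gamma$ be a smooth, symmetric, positive definite matrix on $\cZ$ whose
upper $l\times l$ block equals $\Gamma$ on $Z_{\delta/4}$. With adjoints in
$L^2(\hat w)$, set
\[
\hat\cD=-\sum_{a,b}\hat Y_a^*\hat\Gamma_{ab}\hat Y_b,\qquad
\hat\cD_3=\sum_{a\le l}\hat Y_a^*\kappa\,\cC_a .
\]
Near $Z_\delta$ the modified operators agree with the original ones. Condition
(H3) holds for $(\hat B,\hat Y_a)$ on all of $\cZ$: on the invariant set
$Z_{\delta/2}$ it is inherited, and elsewhere the $\hat Y_a$ span. If $Z=\cZ$, the
hats have no effect.

Let $\hat P_\tau$ be the Markov semigroup generated by $\hat B+\ep\hat\cD$. It
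preserves $\hat w$. It also preserves $C^\infty(\cZ)$, since it comes from a
stochastic differential equation with smooth coefficients. The modified diffusion
agrees with $\zeta$ until it leaves $Z_\delta$. Apply It\^o's formula to $\chi$ up
to the exit time, at which $\chi=0$. By \eqref{eq:cap} and the invariance of
$\hat w$,
\begin{equation}\label{eq:exit}
\mathbb P_w\big(\zeta_\tau\notin Z_\delta\text{ for some }\tau\le s_0/\ep\big)\le C\delta .
\end{equation}
Letting $\delta\to0$, we see that $\zeta$ does not reach $\partial Z$ from
$w$-almost any point, and that $w$ is subinvariant, hence invariant.

We now turn (H3) into a metric on covectors. By compactness, for $T_0$ large the
tensor
\[
\fq=\int_0^{T_0}\Big(1-\frac\tau{T_0}\Big)\bar\Phi_\tau^*\Big(\sum_aY_a\otimes Y_a\Big)d\tau
\]
is positive definite on $\overline Z$. An integration by parts in $\tau$ gives
\begin{equation}\label{eq:q}
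\Lie_B\fq\ge T_0^{-1}\fq-\sum_aY_a\otimes Y_a .
\end{equation}
The same construction applied to $(\hat B,\hat Y_a)$ gives a tensor $\hat\fq$ on
$\cZ$. It yields the following estimate, in which
\[
\|u\|_{(k)}^2=\sum_{i\le k}\ep^i\|\nabla^iu\|^2_{L^2(\hat w)} .
\]

\begin{lem}\label{lem:energy}
Let $k\ge1$, and let $u$ be a smooth solution of
$\partial_\tau u=(\hat B+\ep\hat\cD)u+\ep\sum_a\hat Y_a^*h_a$ with $\hat w(u)=0$.
For all sufficiently small $c_1>0$, depending on $\delta$ and $k$ but not on
$\ep$,
\[
e^{c_1\ep\tau}\|u(\tau)\|_{(k)}^2+\ep\int_0^\tau e^{c_1\ep\tau'}\|\nabla u\|^2_{(k-1)}d\tau'
 \le C_\delta\Big(\|u(0)\|^2_{(k)}+\ep\int_0^\tau e^{c_1\ep\tau'}\|h\|^2_{(k)}d\tau'\Big).
\]
\end{lem}

The proof is in Appendix~\ref{app:B}. The left side controls the full gradient,
although the diffusion is degenerate.

\subsection{Friction and noise: Proof of Theorem~\ref{th:langevin}}
\begin{prop}\label{prop:compare}
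There is $k$, depending on $\delta$, such that the following holds. Let $\nu$ be
as in \eqref{eq:nu}, let $t_n\le t'\le t''$, and let $\phi\in C^\infty(\cZ)$ be
constant outside $Z_{2\delta}$. If $t''\le s_0\ep^{-2}$, then
\[
\big|\nu_{t''}(\chi\phi)-\nu_{t'}(\chi\,\hat P_{\ep(t''-t')}\phi)\big|
 \le C_\delta\sqrt\ep\,\|\phi\|_{(k)}+C\sqrt\delta\,\|\phi\|_\infty ,
\]
with constants independent of $\phi$. If $Z=\cZ$, the last term and the
restriction on $t''$ can be omitted.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:pair} to the function $\mathbf1$, to the coefficients of the
$\Pi_n$ and $\cE_n$, and to their derivatives along the $Y_a$. This fixes $\beta$
and $r$. Let $k=r+8$ and $u=u_0+u_1$, where $u_0(\tau)=\hat P_\tau\phi$ and
\[
\partial_\tau u_1=(\hat B+\ep\hat\cD)u_1+\ep^2\hat\cD_3u_0,\qquad u_1(0)=0 .
\]
The forcing has the form required in Lemma~\ref{lem:energy}, with
$h_a=\ep\kappa\,\cC_au_0$, and
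$\|h\|_{(k-2)}\le C_\delta\sqrt\ep\,\|\nabla u_0\|_{(k-1)}$. Apply that lemma to
$u_0$ minus its mean, with index $k$, and then to $u_1$, with index $k-2$. We get
\begin{equation}\label{eq:sup}
\|u_0(\tau)\|_{(k)}+\ep^{-1/2}\|u_1(\tau)\|_{(k-2)}\le C_\delta\|\phi\|_{(k)} .
\end{equation}
Set $\omega(\tau)=\|\nabla u_0\|_{(r+5)}+\ep^{-1/2}\|\nabla u_1\|_{(r+5)}$. If
$Z\ne\cZ$, add $\|u_0\|_{(0)}+\ep^{-1/2}\|u_1\|_{(0)}$ to $\omega$. By
Lemma~\ref{lem:energy} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:omega}
\ep\int_0^{\ep(t''-t')}\omega\,d\tau\le C_\delta\|\phi\|_{(k)} .
\end{equation}
When $Z=\cZ$, the exponential weight makes this bound uniform in $t''$.

Consider the smooth test function $\Psi(t)=S\,\Pi\big(\chi\,u(\ep(t''-t))\big)$.
It is supported where $\kappa=1$, so the factors $\kappa$ in \eqref{eq:nu} cause
no jumps of $\nu_t(\Psi(t))$. Therefore
\[
\nu_{t''}(\Psi(t''))-\nu_{t'}(\Psi(t'))=\int_{t'}^{t''}\nu_t\big((G+\partial_t)\Psi\big)\,dt .
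\]
By Lemma~\ref{lem:pair} and \eqref{eq:sup}, the left side differs from the
difference in the statement by at most $C_\delta\sqrt\ep\,\|\phi\|_{(k)}$. By
Theorem~\ref{th:expansion},
\[
(G+\partial_t)\Psi=[G,S]\Pi(\chi u)+\sum_{n=4}^6\ep^nS\cE_n(\chi u)+S\,\Pi\,\mathcal R,
\]
\[
\mathcal R=\ep^2[\cD,\chi]u+\ep^3[\cD_3,\chi]u+\ep^3\chi\cD_3u_1 .
\]

We estimate the integral of each term against $\nu_t$ by Lemma~\ref{lem:pair}. A
term with at most $n$ derivatives of $u_0$, $1\le n\le6$, contributes at most
$C_\delta\ep^{-(n-1)/2}\omega$ times its prefactor. For $u_1$ there is a further
factor $\sqrt\ep$. Undifferentiated terms occur only if $Z\ne\cZ$, in which case
they are included in $\omega$. Since $B$ commutes with $S$,
\[
[G,S](vh)=h[X,S]v+\ep J^2\sum_a\big(h[f_a,S]Y_av+(Y_ah)[f_a,S]v\big).
\]
So the first term contributes at most $C_\delta\ep^4\omega$. The term $\cE_n$
contributes at most $C_\delta\ep^{(n+1)/2}\omega\le C_\delta\ep^{5/2}\omega$. The
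operators $[\cD,\chi]$ and $[\cD_3,\chi]$ have orders $1$ and $2$, and $\Pi-1$
gains a factor $\sqrt\ep$. Hence
\[
\big|\nu_t((G+\partial_t)\Psi)-\ep^2\nu_t([\cD,\chi]u_0)\big|\le C_\delta\ep^{5/2}\omega .
\]
As $dt=d\tau/\ep$, \eqref{eq:omega} bounds the time integral of this error by
$C_\delta\sqrt\ep\,\|\phi\|_{(k)}$.

The remaining term vanishes if $Z=\cZ$. Otherwise,
$[\cD,\chi]u_0=u_0\cD\chi+2\Gamma(Y\chi,Yu_0)$, where
$\Gamma(Yu,Yu')=\sum\Gamma_{ab}Y_au\,Y_bu'$. We have $|u_0|\le\|\phi\|_\infty$.
Subtract from $\phi$ its constant value outside $Z_{2\delta}$. The $L^2(\hat w)$
energy identity then gives
\[
2\ep\int_0^\infty\!\!\int_{Z_\delta}\Gamma(Yu_0,Yu_0)\,dw\,d\tau\le4\|\phi\|_\infty^2 .
\]
Since $|\nu_t|\le Cm$, \eqref{eq:cap} and the Cauchy--Schwarz inequality bound the
time integral of $\ep^2|\nu_t([\cD,\chi]u_0)|$ by $C\sqrt\delta\,\|\phi\|_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:langevin}]
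Since $m$ and $w$ are invariant, approximation in $L^1$ reduces the first claim to
$\rho\in C^\infty_c(\cM)$ and $\phi_i\in C^\infty_c(Z)$. Take $\delta$ so small
that their supports lie over $Z_{2\delta}$.

First apply Proposition~\ref{prop:compare} with $\rho=\phi=1$, $n=0$ and $t'=0$.
Together with \eqref{eq:cap} it gives, for $t\le s_0\ep^{-2}$,
\[
\int\Big(1-\prod_{0\le jT_1\le t}\kappa(z_{jT_1})\Big)dm\le C\sqrt\delta+C_\delta\sqrt\ep .
\]
So the factors $\kappa$ can be inserted in the integral of the theorem at this
cost. Next apply the proposition on $[t_{n-1},t_n]$, with $\nu$ built from
$\phi_1,\dots,\phi_{n-1}$. This replaces the last two observables by the single
observable $\phi_{n-1}\hat P_{\ep(t_n-t_{n-1})}\phi_n$ at time $t_{n-1}$. The new
observable is supported in $Z_{2\delta}$, and its supremum norm is at most $C$. By
Lemma~\ref{lem:energy}, its norm $\|\cdot\|_{(k)}$ is at most $C_\delta$. After $n$
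such steps,
\begin{multline}\label{eq:fdd}
\int\rho\prod_i\phi_i(z_{t_i})\,dm=\int\langle\rho\rangle\,
 \hat P_{\ep t_1}\big(\phi_1\hat P_{\ep(t_2-t_1)}(\phi_2\cdots)\big)\,dw+\mathrm{err},\\
|\mathrm{err}|\le C\sqrt\delta+C_\delta\sqrt\ep .
\end{multline}
By \eqref{eq:exit}, the integral on the right differs from the expectation for
$\zeta$ by at most $C\delta$. Let $\ep\to0$ and then $\delta\to0$. If $Z=\cZ$,
there are no cutoff errors and no restriction on the times.
\end{proof}

\subsection{Thermalization: Proof of Theorem~\ref{th:therm}}
The decay rate in Lemma~\ref{lem:energy} depends on $\delta$. To remove this
dependence we use the weighted Poincar\'e inequality
\begin{equation}\label{eq:poinc}
\int v^2\,dw\le\Big(\int v\,dw\Big)^2+C\int I^3|dv|_\fq^2\,dw,\qquad v\in C_c^\infty(Z).
\end{equation}
To prove it, note that by (H1) the function $y=E-H_0$ is a coordinate transverse
to $\partial Z$. The density of $w$ is comparable to $y^\alpha$, with
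$\alpha=d/2-1\ge0$, and $I^3\ge y^2/C$. For a small fixed $y_0$, Hardy's inequality
gives
\[
\int_0^{y_0}v^2y^\alpha\,dy\le C\int_0^{2y_0}(\partial_yv)^2y^{\alpha+2}\,dy+C\int_{y_0}^{2y_0}v^2\,dy .
\]
Apply this to $v$ minus its mean on the connected smooth domain
$Z\cap\{y\ge y_0\}$, and use the usual Poincar\'e inequality on that domain. This
proves \eqref{eq:poinc}.

By invariance and density, it suffices to prove the first claim of the theorem for
$\rho\in C_c^\infty(\cM)$ and $\phi\in C^\infty_c(Z)$ with $w(\phi)=0$. Take
$\delta$ as in the preceding proof. Let $u=\hat P_\tau\phi$ for $\tau\le s_0/\ep$,
and set
\[
e_0=\int\chi^2u^2\,dw,\qquad e_1=\int\chi^2I^3|du|_\fq^2\,dw,\qquad
b=\int\chi^2I^3\sum_a(Y_au)^2\,dw .
\]
The function $u$ is bounded by $\|\phi\|_\infty$, and (H2) gives
$\Gamma\ge c_2I^3$ on $Z$ for some $c_2>0$. By \eqref{eq:cap},
\[
\partial_\tau e_0=-2\ep\int\Gamma\big(Yu,Y(\chi^2u)\big)dw\le-c_2\ep\,b+C\ep\delta .
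\]
The weight $\chi^2I^3$ is invariant under $B$. So by \eqref{eq:q}, the
contribution of $B$ to $\partial_\tau e_1$ is at most $-e_1/T_0+b$. In the
contribution of $\ep\cD$, integrate by parts once. The term quadratic in
$\chi\nabla_{Y_a}du$ is negative definite. Every other term contains at most one
such factor and is absorbed by the Cauchy--Schwarz inequality. Thus
\[
\partial_\tau e_1\le-e_1/T_0+b+C_\delta\ep\|du\|_{(0)}^2 .
\]
Moreover $\partial_\tau\int\chi u\,dw=\ep\int u\,\cD\chi\,dw$, so
$|\int\chi u\,dw|\le C\delta$. Applying \eqref{eq:poinc} to $\chi u$, and using
\eqref{eq:cap}, we get $e_0\le C_1e_1+C\delta$. The constants $c_2$, $T_0$ and
$C_1$ depend only on the system. Hence $\cN=e_0+c_2\ep\,e_1$ satisfies
\[
\partial_\tau\cN\le-2c\ep\,\cN+C\ep\delta+C_\delta\ep^2\|du\|_{(0)}^2,
\]
where $c>0$ depends only on the system. By Lemma~\ref{lem:energy},
$\ep\int_0^\infty\|du\|_{(0)}^2\,d\tau\le C_\delta$. Gronwall's inequality gives
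\[
\|\chi\hat P_\tau\phi\|^2_{L^2(w)}\le e^{-2c\ep\tau}\|\phi\|^2_{L^2(w)}+C\delta+C_\delta\ep .
\]
Insert this in \eqref{eq:fdd} with $n=1$, which does not require $\rho$ to be a
probability density. Let $\ep\to0$ and then $\delta\to0$. If $Z=\cZ$, the terms
$C\delta$ are absent and the argument is valid for all $\tau$.

For the last assertion, let $\phi=F(I)$ with $F\in C_c^\infty(0,\infty)$. Then
$B\phi=0$, so $|\hat P_\tau\phi-\phi|\le\ep\tau\|\cD\phi\|_\infty$ when $\delta$
is small. If $\ep^2t\to0$, then \eqref{eq:fdd} with $\rho=\phi$ gives
$\int\phi(z_0)\phi(z_t)\,dm\to w(\phi^2)$. Hence $\phi(z_t)-\phi(z_0)\to0$ in
$L^2(m)$ for every such $F$, which proves the claim. \qed

\subsection{Time averages: Proof of Theorem~\ref{th:avg}}
Any time interval of length at least $s\ep^{-2}$ splits into intervals with
lengths in $[s\ep^{-2},2s\ep^{-2}]$. By invariance, it suffices to treat $t$ in
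this range. Write $F-m(F)=\phi+F'$, where $\phi=\langle F\rangle-m(F)$ and
$\langle F'\rangle=0$.

By Theorem~\ref{th:therm} with $\rho=\phi$, the squared norm of the time average
of $\phi$ is at most
\[
\frac2t\int_0^te^{-c\ep^2t'}\|\phi\|_{L^2}^2\,dt'+o(1)\le\frac2{cs}\|F\|^2_{L^2}+o(1).
\]
For fixed $t_0$, the average of $F'$ over $[0,t_0]$ converges in $L^2(m)$, as
$\ep\to0$, to its average along the frozen flows. The latter tends to $0$ as
$t_0\to\infty$, since each frozen flow is ergodic. Splitting $[0,t]$ into
intervals of length $t_0$ and a remainder, we conclude that the contribution of
$F'$ tends to $0$. \qed

\appendix

\section{Proofs of Lemmas~\ref{lem:reg} and \ref{lem:pair}}\label{app:A}

In both appendices $\delta$ is fixed, and all constants may depend on it.

\begin{proof}[Proof of Lemma~\ref{lem:reg}]
The orbits that contribute to $\nu_t$ stay over the interior of $Z_{\delta/8}$ up
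to time $t$. There, in the rescaled metric, $G$ and its covariant derivatives are
bounded uniformly in $\ep$. In the local coordinate $y=(z-z_0)/\ep$, the field $G$
converges as $\ep\to0$ to the skew product
\[
\dot x=X_{z_0}(x),\qquad\dot y=W(x,z_0).
\]
The convergence holds with all derivatives for bounded $y$, uniformly in $z_0$.
The time $t$ map of the skew product has derivative
\[
(v,\eta)\mapsto\Big(d\psi_tv,\ \eta+\int_0^td_xW(d\psi_{t'}v)\,dt'\Big).
\]
The integral is at most $C|v|$ for $v\in E^s$. The same holds for $v\in E^0$,
where the integrand is a derivative in $t'$. For $v\in E^u$, the integral is at
most $C|d\psi_tv|$. So the derivative is bounded on $E^0\oplus E^s\oplus T\cZ$,
independently of $t\ge0$.

Consider the cones $\{|v^0|+|v^s|\le|v^u|,\ |\eta|\le K|v^u|\}$, with $K$ large.
Given $\varkappa\ge2$, we can choose $T_1$ so that the time $T_1$ map sends these
cones strictly into themselves and expands their vectors by more than $\varkappa$.
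Any $(d-1)$-plane in a cone is uniformly transverse to
$E^0\oplus E^s\oplus T\cZ$. So the map induced between the normal spaces of such a
plane and of its image has norm less than a constant $C_1$ that is independent of
$T_1$. Take $\varkappa^2\ge2C_1$. For small $\ep$, the same properties hold for
$\Phi=\Phi_{T_1}$.

Let $\cW$ be tangent to the cones and let $\cW'=\Phi\cW$. Their second fundamental
forms satisfy
\[
\mathrm{II}'(d\Phi\,v,d\Phi\,v')=\pi^\perp\big(d\Phi\,\mathrm{II}(v,v')+\nabla d\Phi(v,v')\big),
\]
where $\pi^\perp$ is the projection to the normal space of $\cW'$. Differentiate
$i$ times along $\cW'$. The term containing $\nabla^i\mathrm{II}$ has norm at most
$C_1\varkappa^{-i-2}|\nabla^i\mathrm{II}|\le\frac12|\nabla^i\mathrm{II}|$. The
other terms involve only derivatives of $\Phi^{\pm1}$ and lower derivatives of
$\mathrm{II}$ and $\mathrm{II}'$. By induction on $i$, bounds on
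$|\nabla^i\mathrm{II}|$, $i\le r$, persist under iteration.

A density $\varphi$ on $\cW$ becomes
$\varphi'=\kappa\cdot(\varphi/\mathrm{Jac})\circ\Phi^{-1}$ on $\cW'$, where
$\mathrm{Jac}$ is the Jacobian of $\Phi|_\cW$. We have $0\le\kappa\le1$. The
derivatives of $\kappa$ and of $\log\mathrm{Jac}$ along the manifolds, up to order
$r$, are bounded. Thus, pointwise,
\[
\mathrm{Jac}\cdot|\nabla^i\varphi'|\circ\Phi\le\varkappa^{-i}|\nabla^i\varphi|+C\sum_{i'<i}|\nabla^{i'}\varphi| .
\]
By induction on $i$, the measure $\sum_{i\le r}|\nabla^i\varphi|\,d\!\vol$ after
any number of steps is at most $C$ times the image of its initial value. Each of
the $n$ factors $\phi_i(z_{t_i})$, and the last incomplete step, changes the
bounds by a fixed factor only. At each step we restrict the manifolds to a
neighborhood of the support of the density.

It remains to decompose $\rho\kappa m$. Use a finite partition of unity
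subordinate to small product charts. Foliate each chart by parallel $(d-1)$-discs,
with $z$ constant, that are tangent to the cones. The resulting densities are
smooth and compactly supported on the leaves, and (i)--(iii) hold at time $0$.
Since $m$ is invariant, the preceding estimates give (i)--(iii) at all times.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pair}]
Let $b$ be either $Sv$ or $\ep^{-3}[P,S]v$. Over a neighborhood of $Z_\delta$, the
derivatives $\partial_z^\alpha v$, $|\alpha|\le4$, are bounded in a fixed Sobolev
space of negative order. The range of $S$ involves only frequencies
$O(\ep^{-\beta})$. So for $\beta$ small, Sobolev embedding bounds the
corresponding derivatives of $Sv$, $PSv$ and $SPv$ by $C\ep^{-1}$. Hence
\begin{equation}\label{eq:crude}
\sup|\partial_z^\alpha b|\le C\ep^{-4},\qquad|\alpha|=4 .
\end{equation}
The operators $S$ and $\ep^{-3}(S-1)$ are given by bounded families of symbols in
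$\sqrt\Delta$, of orders $0$ and $3/\beta$. They therefore form bounded families
of pseudodifferential operators of these orders \cite[Ch.~XII]{Ta}. Also
$[P,S]=[P,S-1]$. So there is $k$ such that, uniformly in $\ep$ and locally
uniformly in $z_0$, the functions $b_\alpha=\partial_z^\alpha b(\cdot,z_0)$,
$|\alpha|\le3$, are bounded in $H^{-k}$ and are microlocally bounded in $C^\infty$
away from $E^*_{z_0}$. Set $r=k+2d$.

Let $\cW$ satisfy (i) and (ii) of Lemma~\ref{lem:reg}, and let
$\varphi\in C_c^\infty(\cW)$ be supported where $z$ is within $C\ep$ of $z_0$. We
claim that
\begin{equation}\label{eq:frozen}
\Big|\int_\cW b_\alpha(x)\,\varphi\,d\!\vol\Big|\le C\int_\cW\sum_{i\le r}|\nabla^i\varphi|\,d\!\vol .
\end{equation}
Localize in a small chart of $\Sigma$. The Fourier transform of $b_\alpha$ is
$O((1+|\xi|)^k)$, and it decreases rapidly outside a narrow cone around
$E^*_{z_0}$. For $\xi$ in this cone, (i) shows that the gradient of $\xi\cdot x$
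along $\cW$ has length at least $|\xi|/C$. By (ii) we can integrate by parts $r$
times, which bounds $|\int_\cW e^{i\xi\cdot x}\varphi|$ by $(1+|\xi|)^{-r}$ times
the right side of \eqref{eq:frozen}. Outside the cone we use the trivial bound.
Since $\dim\Sigma=2d-1$, Fourier inversion gives \eqref{eq:frozen}.

Now cover $Z_\delta$ by balls of radius $\ep$ with bounded overlap. Take a
subordinate partition of unity whose derivatives are bounded in the rescaled
metric. On the ball centered at $z_0$, expand $b$ in $z-z_0$ up to degree $3$. By
\eqref{eq:crude} the remainder is bounded, so its total contribution to
$\nu_t(hb)$ is at most $C\|h\|_{L^1(w)}$. To each Taylor term apply
\eqref{eq:frozen}, taking for $\varphi$ the product of the density from
Lemma~\ref{lem:reg}, the partition function, the monomial in $z-z_0$, and $h$.
Along $\cW$, the derivatives of $z$ up to order $r$ are $O(\ep)$. By (iii), the
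contribution of the ball is at most $C\sum_{i\le r}\ep^i\int|\nabla^ih|\,dw$, the
integral being over that ball. Summing over the balls proves the lemma.
\end{proof}

\section{Proof of Lemma~\ref{lem:energy}}\label{app:B}

We drop the hats. Tensors are measured with $\fq$, and $\nabla$ is the Levi-Civita
connection of the dual metric. Norms are in $L^2(w)$ unless otherwise indicated.
Set
\[
a_i=\|\nabla^iu\|^2,\qquad b_i=\sum_a\|\nabla_{Y_a}\nabla^iu\|^2 .
\]
Write the equation as $\partial_\tau u=Bu+\ep\sum_aY_a^*\mathcal H_a$, where
$\mathcal H_a=h_a-\sum_b\Gamma_{ab}Y_bu$. Since $B$ preserves $w$ and $\Gamma$ is
positive definite,
\begin{equation}\label{eq:a0}
\partial_\tau a_0\le-c\ep\,b_0+C\ep\|h\|^2 .
\end{equation}

Let $i\ge1$ and $\cT=\nabla^iu$. The tensor $\nabla^i(Bu)-\Lie_B\cT$ involves only
the $\nabla^ju$ with $1\le j<i$. Since $B$ preserves $w$, \eqref{eq:q} gives
\[
2\int\langle\Lie_B\cT,\cT\rangle_\fq\,dw=-\int(\Lie_B\fq^{\otimes i})(\cT,\cT)\,dw
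 \le-\frac i{T_0}a_i+Cb_{i-1}+C\sum_{1\le j<i}a_j .
\]
Here we used that the contraction of $\cT$ with $Y_a$, in any slot, equals
$\nabla_{Y_a}\nabla^{i-1}u$ up to curvature terms of lower order.

For the other part of the equation, commute derivatives and integrate by parts
once. This gives
\[
\int\langle\nabla^iY_a^*\mathcal H_a,\cT\rangle_\fq\,dw
 =\int\langle\nabla^i\mathcal H_a,\nabla_{Y_a}\cT\rangle_\fq\,dw+O(\|\mathcal H_a\|_{H^i}\|\cT\|).
\]
Moreover
\[
\nabla^i\mathcal H_a=\nabla^ih_a-\sum_b\Gamma_{ab}\nabla_{Y_b}\cT+O\Big(\sum_{1\le j\le i}|\nabla^ju|\Big).
\]
So the sum over $a$ of these integrals is at most
$-cb_i+C\sum_{1\le j\le i}a_j+C\|h\|^2_{H^i}$. It is multiplied by $\ep$ in the
equation. For small $\ep$ we obtain
\begin{equation}\label{eq:ai}
\partial_\tau a_i\le-ca_i-c\ep\,b_i+Cb_{i-1}+C\sum_{1\le j<i}a_j+C\ep\|h\|^2_{H^i}.
\end{equation}

Let $\cN=\sum_{i\le k}\eta_i\ep^ia_i$, where $\eta_0=1$ and each $\eta_i>0$ is
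small enough compared with the preceding ones, independently of $\ep$. Add
\eqref{eq:a0} and the inequalities \eqref{eq:ai} with these weights. The term
$C\eta_i\ep^ib_{i-1}$ is absorbed by the term $-c\eta_{i-1}\ep^ib_{i-1}$ of the
preceding level. The terms $C\eta_i\ep^ia_j$, $1\le j<i$, are absorbed by
$-c\eta_j\ep^ja_j$. Thus
\[
\partial_\tau\cN\le-c\sum_{1\le i\le k}\ep^ia_i+C\ep\|h\|^2_{(k)}
 =-c\ep\|\nabla u\|^2_{(k-1)}+C\ep\|h\|_{(k)}^2 .
\]
The quantity $\cN$ is comparable to $\|u\|_{(k)}^2$. Since $u$ has mean zero and
$\cZ$ is connected, the Poincar\'e inequality gives
$\cN\le C\|\nabla u\|^2_{(k-1)}$. Multiplying by $e^{c_1\ep\tau}$, with $c_1$
small, and integrating proves the lemma. \qed

\end{document}
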